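\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\C}{{\mathbf{C}}}
\newcommand{\N}{{\mathbf{N}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\setcounter{tocdepth}{1}

\title{Singularity exponents and infinitely generated valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  By a theorem of Favre and Jonsson, every plurisubharmonic germ in two
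  variables is dominated by a germ with logarithmic singularities and the
  same singularity exponent. We prove that this fails in every dimension
  $n\ge3$, even if arbitrary real exponents are allowed. The reason is
  algebraic: there is a graded system of ideals whose log-canonical
  threshold is computed by a unique valuation, and the graded algebra of
  this valuation is not finitely generated. We obtain the valuation as a
  limit of toric degenerations of $\C^3$, indexed by solutions of the
  equation $a^2+b^2+c^2+1=4abc$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
This paper is about the valuations that compute the singularity exponent
of a plurisubharmonic (psh) function, or of a graded system of ideals. We
determine the dimensions in which such a valuation can always be chosen
finitely generated.

Let $u$ be a psh germ at the origin in $\C^n$. Its \emph{singularity
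exponent} $c(u)$ is the supremum of the numbers $c>0$ for which $e^{-2cu}$
is integrable near the origin. We assume that it is finite.

\smallskip
For $n=2$, Favre and Jonsson~\cite{FJ} showed that $c(u)$ is the minimum
of an explicit function on the valuative tree, and that the minimum is
attained at a monomial valuation or at a smooth curve. In analytic terms,
there are coordinates $(x,y)$ and a function
$\Phi=\log\max\{|x|^s,|y|^t\}$ or $\Phi=s\log|x|$ such that
\begin{equation}\label{e-star}
  u\le\Phi+O(1)\qquad\text{and}\qquad c(\Phi)=c(u).\tag{$\star$}
\end{equation}
Thus, however wild $u$ may be, the divergence of $\int e^{-2c(u)u}$ is
caused by finitely many holomorphic functions. The openness conjecture of
Demailly and Koll\'ar~\cite{DK}, which asserts this divergence, follows at
once.

Favre and Jonsson expected most of their results to hold in all
dimensions, and much of this has been confirmed. The valuative formula for
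$c(u)$ was extended in~\cite{BFJ}. The openness conjecture was proved by
Berndtsson~\cite{Ber}, and its strong form by Guan and Zhou~\cite{GZ}, by
$L^2$ methods that do not produce a function $\Phi$. On the algebraic
side, Jonsson and Musta\c{t}\u{a}~\cite{JM} showed that the log-canonical
threshold of a graded system of ideals is computed by some valuation, and
Xu~\cite{Xu} proved their conjecture that this valuation can be chosen
quasimonomial. Further problems on the set of these valuations are
collected in~\cite{XZ2}.

\smallskip
What remains of~\eqref{e-star}? One cannot ask for a monomial $\Phi$ when
$n\ge3$, so we allow any $\Phi$ with \emph{logarithmic singularities}, in
the wide sense that
\begin{equation*}
  \Phi=\max_i\sum_j c_{ij}\log|\phi_j|
\end{equation*}
for finitely many holomorphic germs $\phi_j$ and real numbers
$c_{ij}\ge0$. Our main result is that even this is not enough.

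\emph{For every $n\ge3$ there is a psh germ $u$ on $\C^n$, with an
isolated singularity and $c(u)=1$, such that $c(\Phi)>1$ for every
$\Phi\ge u+O(1)$ with logarithmic singularities}
(Theorem~\ref{T-psh}).

Behind this statement lies the following one.

\emph{For every $n\ge3$ there is a graded system of primary ideals on
$(\C^n,0)$ whose log-canonical threshold is computed by exactly one
valuation $\nu_\star$, up to scaling, and the graded algebra of
$\nu_\star$ is not finitely generated} (Theorem~\ref{T-alg}).

So ``quasimonomial'' cannot be replaced by ``finitely generated'' in Xu's
theorem, even on a smooth threefold. In particular, a threshold need not
be computed by a Koll\'ar valuation in the sense of Liu and Xu~\cite{LX}.

This should be compared with the positive results in K-stability. The
valuations computing the stability threshold of a K-unstable Fano variety,
and those minimizing the normalized volume of a klt singularity, compute
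thresholds of graded systems. They are finitely generated, by theorems of
Liu, Xu and Zhuang~\cite{LXZ} and of Xu and Zhuang~\cite{XZ1}. A
divisorial valuation computing a threshold is finitely generated as
well~\cite{Blu}. Infinitely generated log canonical places were known,
see~\cite[Section~6]{LXZ} and the related example in~\cite{AZ}. But the
threshold of a pair is also computed by divisors, so such places do not
obstruct~\eqref{e-star}. The new point is that $\nu_\star$ is the
\emph{only} valuation computing its threshold.

\smallskip
Let us explain the construction for $n=3$. The positive integer solutions
of
\begin{equation*}
  a^2+b^2+c^2+1=4abc
\end{equation*}
can be \emph{mutated}, by replacing $a$ with $4bc-a$. Starting from
$(1,1,1)$ and always replacing the smallest entry, we obtain the triples
of consecutive terms in the sequence
\begin{equation*}
  1,\ 1,\ 1,\ 3,\ 11,\ 131,\ 5761,\ \dots
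\end{equation*}
To each triple we attach a triangle of valuations on $(\C^3,0)$. The
valuations in its interior degenerate $\C^3$ to the quotient of $\C^3$ by
an abelian group of order $abc$. Consecutive triangles have two vertices
in common, and they shrink to the valuation $\nu_\star$.

The rest is an argument of Liouville type. Suppose $a<b<c$. The triangle
of $(a,b,c)$ has a vertex at distance $O(c^{-2})$ from $\nu_\star$. The
toric degeneration shows that a valuation which nearly dominates this
vertex, and has no greater log discrepancy, is close to it; the error is
amplified by a factor of order $c^2/a^2$. Since $a\to\infty$, the
approximation wins, and this gives uniqueness. On the other hand, the
whole triangle dominates $\nu_\star$ up to an error $O(c^{-2})$, although
its size is much larger than $c^{-2}$. This cannot happen at the unique
minimum of a piecewise linear function, and it rules out both finite
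generation and~\eqref{e-star}.

The model for the construction is the family of degenerations of the
projective plane indexed by Markov triples, due to Hacking and
Prokhorov~\cite{HP}. The trinomial hypersurface joining two neighboring
degenerations comes from that theory, see~\cite{Hac} and, for general
mutations, Ilten~\cite{Ilt}. Similar configurations of triangles occur in
the scattering diagrams of~\cite{Pri,Bou}. Our Lemma~\ref{L-cocycle} is a
special case of Altmann's computation of first order deformations of toric
varieties~\cite{Alt}. We give direct proofs of what we need from these
sources.

\smallskip
Section~\ref{sec-back} recalls standard facts on valuations. In
Section~\ref{sec-bases} we describe toric degenerations by bases of the
power series ring, and put such bases in normal form. Mutations are
constructed in Section~\ref{sec-mut}. We study the limit valuation in
Section~\ref{sec-limit}, and prove the two main theorems in
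Section~\ref{sec-exp}. An appendix contains the proofs of two estimates
for log discrepancies.

\section{Background}\label{sec-back}
Our general reference for this section is~\cite{JM}.

\subsection{Conventions}
We write $\cO_0$ for the ring of holomorphic germs at the origin in
$\C^n$, and $R=\C[[z_1,\dots,z_n]]$ for its completion. The maximal ideal
of either ring is denoted by $\fm$. The set $\N$ contains $0$.

\subsection{Valuations}\label{sec-val}
(\cite[Sections~3--5]{JM}.)
By a \emph{valuation} we mean a nontrivial real valuation of the fraction
field of $\cO_0$ that is nonnegative on $\cO_0$. We do not normalize
valuations. We write $\mu\le\nu$ if $\mu(f)\le\nu(f)$ for all
$f\in\cO_0$. A valuation is \emph{centered} if $\nu(\fm)>0$. In that case
$\nu(f)$ is the value of any sufficiently long truncation of $f$, so $\nu$
is determined by its values on polynomials. Its \emph{graded algebra} is
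\begin{equation*}
  \gr_\nu=\bigoplus_{t\ge0}\{\nu\ge t\}/\{\nu>t\}.
\end{equation*}

Every valuation has a \emph{log discrepancy} $A(\nu)\in(0,\infty]$, called
thinness in~\cite{FJ}. The function $A$ is homogeneous of degree one, and
lower semicontinuous for pointwise convergence. The log discrepancy of a
centered valuation is that of its restriction to the polynomial ring. A
valuation is \emph{quasimonomial} if it is monomial in suitable
coordinates on a smooth birational model. This holds whenever its value
group has rational rank $n$.

The log-canonical threshold of a nonzero ideal $I\subset\fm$ is
$c(I)=\inf_\nu A(\nu)/\nu(I)$. Since $c(\fm)=n$, we have
\begin{equation}\label{e-max}
  \nu(\fm)\le A(\nu)/n.
\end{equation}

\subsection{Logarithmic singularities}\label{sec-log}
Let $\Phi=\max_i\sum_jc_{ij}\log|\phi_j|$ be as in the introduction, with
$\phi_j\in\cO_0\setminus\{0\}$, and set
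$\nu(\Phi)=\min_i\sum_jc_{ij}\nu(\phi_j)$. Choose a log resolution $\pi$
of the ideal $\fm\prod_j\phi_j$. The valuations that are monomial with
respect to its normal crossing divisor form, together with the trivial
valuation, a finite complex of cones $\Delta_\pi$. On each cone, $A(\nu)$,
$\nu(\fm)$ and $\nu(\phi_j)$ are linear. Every valuation $\nu$ has a
retraction $r_\pi\nu\in\Delta_\pi$. It takes the same values as $\nu$ on
$\fm$ and on the $\phi_j$, and satisfies $A(r_\pi\nu)\le A(\nu)$.

By the change of variables formula, the integral of $e^{-2c\Phi}$ near the
origin converges iff the integral of $e^{-2(A(\nu)-c\nu(\Phi))}$ over each
cone does. Hence
\begin{equation}\label{e-cPhi}
  c(\Phi)=\inf_\nu\frac{A(\nu)}{\nu(\Phi)},
\end{equation}
and the infimum is attained on $\Delta_\pi$.

\subsection{Graded systems}\label{sec-graded}
(\cite[Sections~2 and~6]{JM}.)
A graded system $I_\bullet$ consists of nonzero ideals $I_k\subset\cO_0$,
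$k\ge1$, with $I_kI_l\subset I_{k+l}$. One sets
$\nu(I_\bullet)=\inf_k\nu(I_k)/k$ and $c(I_\bullet)=\sup_kk\,c(I_k)$. Then
\begin{equation}\label{e-cI}
  c(I_\bullet)=\inf_\nu\frac{A(\nu)}{\nu(I_\bullet)},
\end{equation}
and the infimum is unchanged if only divisorial valuations are used. A
valuation attaining it is said to \emph{compute} $c(I_\bullet)$. By Xu's
theorem~\cite[Theorem~1.1]{Xu}, a finite threshold of a graded system on a
smooth variety is computed by at least one quasimonomial valuation. This
applies to systems of $\fm$-primary ideals, as these are generated by
polynomials.

If $\mu$ is centered and $I_k=\{\mu\ge k\}$, then the $I_k$ are
$\fm$-primary, and by~\cite[Lemma~2.4]{JM} we have
\begin{equation}\label{e-valideal}
  \nu(I_\bullet)=\max\{t\ge0\ ;\ \nu\ge t\mu\}.
\end{equation}

\section{Toric bases}\label{sec-bases}
Fix a subgroup $M\subset\Z^n$ of finite index containing the vector
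$p=(1,\dots,1)$, and set $S=M\cap\N^n$. This monoid is finitely generated,
and it generates the group $M$. A \emph{weight} is a vector
$\ell\in\R_{>0}^n$, viewed as a linear form on $M$. A submonoid
$Q\subset M$ is \emph{positive} if $S\subset Q$, if $Q\cap(-Q)=\{0\}$, and
if some weight is nonnegative on $Q$. We write $Q^\vee$ for the cone of
all such weights.

\begin{Def}\label{D-basis}
  Let $Q$ be a positive monoid. A \emph{$Q$-basis} is a family
  $(f_m)_{m\in S}$ in $R$, with $f_0=1$ and tending to zero
  $\fm$-adically, such that every element of $R$ is in a unique way a sum
  $\sum_ma_mf_m$ with $a_m\in\C$, and such that
  \begin{equation}\label{e-product}
    f_mf_{m'}=f_{m+m'}
    +\sum_{e\in Q\setminus\{0\}}\gamma_e(m,m')f_{m+m'+e}.
  \end{equation}
  Here $\gamma_e(m,m')\in\C$ is understood to be zero if
  $m+m'+e\notin S$. A \emph{$Q$-change} replaces each $f_m$, $m\ne0$, by
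  an element of the form
  $f_m+\sum_{e\in Q\setminus\{0\}}\beta_e(m)f_{m+e}$, with the same
  convention.
\end{Def}

Given $\ell\in Q^\vee$, order $M$ by the values of $\ell$, breaking ties
by a total group ordering for which $Q$ is nonnegative. Each element of
$S$ then has finitely many predecessors in $S$. A $Q$-change is
unitriangular for this ordering. It therefore turns a $Q$-basis into a
$Q$-basis, and its inverse is a $Q$-change. By~\eqref{e-product}, the
smallest index in the expansion of a product is the sum of the smallest
indices for the factors. Hence
\begin{equation*}
  \nu_\ell\Big(\sum_ma_mf_m\Big)=\min\{\ell(m)\ ;\ a_m\ne0\}
\end{equation*}
defines a valuation on $R$, and by restriction on $\cO_0$. It is not
affected by $Q$-changes.

The ideal $\{\nu_\ell>0\}$ has codimension one, so it equals $\fm$, and
$\nu_\ell(\fm)$ is the minimum of $\ell$ on $S\setminus\{0\}$. As
$f_m\to0$, any given power of $\fm$ contains $\{\nu_\ell\ge t\}$ for large
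$t$. If $\ell\le\ell'$ coordinatewise, then $\nu_\ell\le\nu_{\ell'}$.
Finally, if $\ell$ is interior to $Q^\vee$, then $\gr_{\nu_\ell}$ is the
monoid algebra $\C[S]$.

\subsection{Properties}
Call a weight \emph{generic} if its coordinates are linearly independent
over $\Q$. The following two estimates are proved in the appendix.

\begin{Prop}\label{P-disc}
  Consider a $Q$-basis, where $Q^\vee$ has nonempty interior.
  \begin{itemize}
  \item[(i)] We have $A(\nu_\ell)\le\ell(p)$ for all $\ell\in Q^\vee$.
  \item[(ii)] Let $\ell$ be a generic weight in the interior of $Q^\vee$,
    and $g$ a polynomial with $\nu_\ell(g)=k\,\ell(p)$ for an integer
    $k\ge1$. Then $\nu(g)\le kA(\nu)$ for every valuation $\nu$.
  \end{itemize}
\end{Prop}

In the rest of this section, and in the next one, we take $n=3$. Given a
triple $h=(h_1,h_2,h_3)$ of pairwise coprime positive integers, we use the
lattice
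\begin{equation*}
  M_h=\{m\in\Z^3\ ;\ m_j\equiv m_k \bmod h_i
  \text{ whenever }\{i,j,k\}=\{1,2,3\}\}.
\end{equation*}
The letters $i,j,k$, when used together, always denote a permutation of
$1,2,3$. We let $E_i$ be the generator of $S$ on the $i$th axis, so that
$E_1=(h_2h_3,0,0)$.

An \emph{$i$-relation} is a triple $(r,s,t)$ of elements of $S$ such that
$r+s=h_it$ and whose coordinates of indices $j,k$ are $(h_i,0)$, $(0,h_i)$
and $(1,1)$, respectively. Such triples exist by the Chinese remainder
theorem. An element $e\in M_h$ is \emph{singular of type $i$} if
\begin{equation*}
  e_j=e_k\qquad\text{and}\qquad-h_i\le e_j\le-2.
\end{equation*}
Geometrically, $\Spec\C[S]$ has a singularity of type $A_{h_i-1}$ along
its $i$th axis, and the singular elements are the weights of the
deformations of this singularity. The next result says that no other
weights matter.

\begin{Prop}\label{P-normal}
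  Let $P,Q\subset M_h$ be positive monoids such that $P$ contains every
  singular element of $Q$. Then any $Q$-basis can be turned into a
  $P$-basis by a $Q$-change.
\end{Prop}

\subsection{Proofs}
Fix $e\in M_h$ with $-e\notin S$. An \emph{$e$-cocycle} is a symmetric
function $\gamma:S\times S\to\C$ that satisfies
\begin{equation*}
  \gamma(m,m')+\gamma(m+m',m'')=\gamma(m,m'+m'')+\gamma(m',m''),
\end{equation*}
and such that $\gamma(m,m')=0$ if $m=0$ or $m+m'+e\notin S$. For
$\beta:S\to\C$ we set $\partial\beta(m,m')=\beta(m)+\beta(m')-\beta(m+m')$.
We call $\gamma$ \emph{trivial} if $\gamma=\partial\beta$ for a function
$\beta$ vanishing on the set
\begin{equation*}
  Z_e=\{m\in S\ ;\ m+e\notin S\}.
\end{equation*}
For such a $\beta$, and for $e\in Q\setminus\{0\}$, the substitution
\begin{equation}\label{e-subst}
  f_m\mapsto f_m-\beta(m)f_{m+e}
\end{equation}
is a $Q$-change. It subtracts $\partial\beta$ from $\gamma_e$, and it does
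not alter $\gamma_{e'}$ unless $e'\in e+Q$.

\begin{Lemma}\label{L-cocycle}
  Every $e$-cocycle $\gamma$ is of the form $\partial\beta$. If $e$ is not
  singular, then $\gamma$ is trivial. If $e$ is singular of type $i$, then
  the number
  \begin{equation*}
    \kappa(\gamma)=\beta(r)+\beta(s)-h_i\beta(t)
  \end{equation*}
  depends neither on $\beta$ nor on the $i$-relation $(r,s,t)$, and
  $\gamma$ is trivial iff $\kappa(\gamma)=0$.
\end{Lemma}
\begin{proof}
  The rule $(a,m)+(a',m')=(a+a'+\gamma(m,m'),m+m')$ makes $\C\times S$ a
  cancellative commutative monoid. The associated group contains $\C$, and
  retracts onto it because $\C$ is divisible. If $\beta(m)$ is the image
  of $(0,m)$ under a retraction, then $\gamma=\partial\beta$. The function
  $\beta$ is unique up to a linear form. So $\gamma$ is trivial iff
  $\beta$ agrees with a linear form on $Z=Z_e$.

  We may assume that $Z\ne\emptyset$. Since $-e\notin S$, we may also
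  assume that $e_1>0$; then $e$ can only be singular of type $1$. If
  $m+m'\in Z$, then $m,m'\in Z$ and $\beta(m+m')=\beta(m)+\beta(m')$.
  Moreover, $Z$ is stable under addition of $E_1$, and contains $E_1$.

  Fix a $1$-relation $(r,s,t)$. For $m\in Z$ and $N$ large, $m+NE_1$ is a
  sum of copies of $E_1,r,s,t$, and those that occur lie in $Z$. Thus a
  linear form that agrees with $\beta$ on $Z\cap\{E_1,r,s,t\}$ agrees with
  it on $Z$. The only linear relation between these four vectors is
  $r+s=h_1t$. Hence $\gamma$ is nontrivial iff
  \begin{equation*}
    r,s,t\in Z\qquad\text{and}\qquad\beta(r)+\beta(s)\ne h_1\beta(t).
  \end{equation*}

  Suppose this is the case. Then $r+s\notin Z$, so $e_2,e_3\ge-h_1$. From
  $r,s\in Z$ we now get $e_2,e_3\le-1$. As $e_2\equiv e_3$ modulo $h_1$,
  it follows that $e_2=e_3$, and $t\in Z$ gives $e_2\le-2$. Thus $e$ is
  singular.

  Conversely, if $e$ is singular, then $r,s,t\in Z$. Any other
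  $1$-relation has the form $(r+aE_1,s+bE_1,t+cE_1)$ with $a+b=h_1c$, so
  it gives the same number $\kappa(\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-normal}]
  We first reduce to the case when $Q$ is finitely generated. Fix a finite
  set $G$ of nonzero generators of $S$, and consider monomials in the
  elements $f_g$, $g\in G$. Each monomial has a degree in $S$. Replacing
  every $f_m$ by a monomial of degree $m$ is a $Q$-change; let us make it.
  Since $S$ is finitely presented, there are finitely many pairs
  $(U_\alpha,U'_\alpha)$ of monomials, of a common degree $m_\alpha$, such
  that any two monomials of equal degree are joined by successively
  exchanging factors $U_\alpha$ and $U'_\alpha$.

  The indices in the expansion of $U_\alpha-U'_\alpha$ have the form
  $m_\alpha+e$ with $e\in Q\setminus\{0\}$. By Dickson's lemma, finitely
  many of them generate an ideal of $S$ containing all the others. Hence
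  all these elements $e$, for all $\alpha$, lie in a finitely generated
  monoid $Q_0$ with $S\subset Q_0\subset Q$. It follows that any monomial
  of degree $m$ is the sum of $f_m$ and of a series of monomials with
  degrees in $m+(Q_0\setminus\{0\})$. Some weight is at least $1$ on
  $Q_0\setminus\{0\}$, so this rewriting can be iterated and converges.
  Applying it to $f_mf_{m'}$, we see that our basis is a $Q_0$-basis.

  We may thus assume that $Q$ is finitely generated. Choose a generic
  weight $\ell$ that is positive on $Q\setminus\{0\}$. Only finitely many
  elements of $Q$ lie below any given value of $\ell$. Let $e$ be the
  element of $Q\setminus P$ with $\gamma_e\ne0$ for which $\ell(e)$ is
  least. We cannot have $e=e'+e''$ with $\gamma_{e'}$ and $\gamma_{e''}$
  nonzero, since then $e',e''\in P$. Associativity of~\eqref{e-product}
  therefore says that $\gamma_e$ is an $e$-cocycle. As $e$ is not
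  singular, Lemma~\ref{L-cocycle} allows us to remove $\gamma_e$ by a
  substitution~\eqref{e-subst}. This does not alter $\gamma_{e'}$ when
  $\ell(e')<\ell(e)$. We repeat the procedure. If it does not stop, then
  $\ell(e)\to\infty$, so the substitutions converge to a $Q$-change. The
  result is a $P$-basis.
\end{proof}

\section{Mutations}\label{sec-mut}
Consider the equation
\begin{equation}\label{e-markov}
  h_1^2+h_2^2+h_3^2+1=4h_1h_2h_3.
\end{equation}
The \emph{mutation at $i$} of a solution $h$ replaces $h_i$ by
$h_i'=4h_jh_k-h_i$. This is again a solution, and
$h_ih_i'=h_j^2+h_k^2+1$. We call $h$ \emph{admissible} if it is obtained
from $(1,1,1)$ by a sequence of mutations. By induction, the entries of an
admissible triple are positive, odd and pairwise coprime.

\subsection{The triangle of a triple}\label{sec-triangle}
Let $h$ be admissible, and write $H=4h_1h_2h_3$. Set
\begin{equation*}
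  \tau_h=\{\ell\in\R^3\ ;\ \ell_1+\ell_2+\ell_3=1,\
  \ell_i\ge h_i^2/H\text{ for }i=1,2,3\}.
\end{equation*}
By~\eqref{e-markov}, this is a triangle with vertices
\begin{equation}\label{e-vertex}
  V_1=H^{-1}(h_1^2+1,h_2^2,h_3^2),
\end{equation}
and similarly $V_2$ and $V_3$. Define $\delta_i=4E_i-h_ip\in M_h$. For
instance,
\begin{equation*}
  \delta_1=(h_1',-h_1,-h_1).
\end{equation*}
The function $\ell\mapsto\ell(\delta_i)$ is nonnegative on $\tau_h$ and
vanishes exactly on the side opposite to $V_i$. In particular, the three
vectors $\delta_i$ are linearly independent. Each is primitive in $M_h$.
Indeed, if $\delta_1/d\in M_h$, then $d$ divides $h_1$, so
$4E_1/d\in M_h$ and $d$ divides $4$; but $h_1$ is odd.

Let $P_h$ be the set of $e\in M_h$ such that, for each $i$,
\begin{equation*}
  \text{either}\quad V_i(e)>0\qquad\text{or}\qquad
  e\in\N\delta_j+\N\delta_k.
\end{equation*}
This is a positive monoid, and $P_h^\vee$ is the cone over $\tau_h$. A
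$P_h$-basis thus defines a valuation $\nu_\ell$ for each $\ell\in\tau_h$.

If a sum of two elements of $P_h$ lies in $\N\delta_i$, then so do both
terms. In particular, for any $P_h$-basis, $\gamma_{\delta_i}$ is a
$\delta_i$-cocycle. When $h_i\ge2$, the vector $\delta_i$ is singular of
type $i$, and we set $\kappa_i=\kappa(\gamma_{\delta_i})$. A $P_h$-change
adds a trivial cocycle to $\gamma_{\delta_i}$, so it preserves $\kappa_i$.
Concretely, for any $i$-relation $(r,s,t)$,
\begin{equation}\label{e-kappa}
  \kappa_i\text{ is the coefficient of }f_{h_it+\delta_i}
  \text{ in }f_rf_s-f_t^{h_i}.
\end{equation}
Note that $h_it+\delta_i$ lies on the $i$th axis.

\begin{Def}
  A $P_h$-basis is \emph{good} if $\kappa_i\ne0$ for every $i$ with
  $h_i\ge2$.
\end{Def}

The monomials form a good basis for $h=(1,1,1)$. The following theorem
propagates good bases to all admissible triples.

\begin{Thm}\label{T-mut}
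  Let $h$ be admissible, and let $h'$ be its mutation at $i$. Given a good
  $P_h$-basis, there is a good $P_{h'}$-basis whose valuations at the
  vertices $V'_j$ and $V'_k$ of $\tau_{h'}$ equal those of the given basis
  at $V_j$ and $V_k$, respectively.
\end{Thm}

\begin{Example}
  Let $h=(1,1,1)$ and $h'=(3,1,1)$, and set $w=z_2z_3-z_1^3$. The products
  $z_1^aw^bz_2^kz_3^l$ with $kl=0$, indexed by $(b,a+3k,a+3l)$, form a
  good $P_{h'}$-basis. The valuation at the new vertex takes the values
  $\frac16,\frac14,\frac14,\frac56$ on $z_1,z_2,z_3,w$.
\end{Example}

\subsection{The algebra on a wall}\label{sec-wall}
From now on $i=1$, and primes denote the objects attached to $h'$. We
write $M$, $P$ for $M_h$, $P_h$. Consider the algebra
\begin{equation*}
  B=\C[x,w,y_2,y_3]/(y_2y_3-x^{h_1'}-w^{h_1}).
\end{equation*}
The monomials $x^aw^by_2^ky_3^l$ with $kl=0$ form a basis of $B$. To such
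a monomial we attach the two vectors
\begin{equation*}
  m=(a,\,b+kh_1,\,b+lh_1)\qquad\text{and}\qquad
  \sigma(m)=(b,\,a+kh_1',\,a+lh_1').
\end{equation*}
Since $h_1'\equiv-h_1$ modulo $h_2h_3$, we have $m\in M$ iff
$\sigma(m)\in M'$. In that case we denote the monomial by $X_m$. We obtain
a bijection $\sigma:S\to S'$, with $\sigma(p)=p$, $\sigma(E_2)=E_2'$ and
$\sigma(E_3)=E_3'$.

Expanding powers of $y_2y_3$ gives
\begin{equation}\label{e-model}
  X_mX_{m'}=X_{m+m'}+\sum_{q\ge1}\gamma^B_q(m,m')X_{m+m'+q\delta_1}.
\end{equation}
If $(r,s,t)$ is a $1$-relation, then
$X_rX_s-X_t^{h_1}=X_{h_1t+\delta_1}$. So $\kappa(\gamma^B_1)=1$ when
$h_1\ge2$. The situation is symmetric in $h$ and $h'$. When the monomials
are indexed by $S'$ through $\sigma$, the same statements hold with
$\delta_1'$ and $h_1'$.

The formula $L(a,b+kh_1,b)=(b,a+kh_1',a)$, for $a,b,k\in\Z$, defines an
isomorphism $L:M\to M'$. It satisfies $L(\delta_1)=-\delta_1'$, and
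$\sigma(m)=L(m)-l\delta_1'$ for $m$ as above. We use $L$ to identify
\begin{equation*}
  \bar M:=M/\Z\delta_1=M'/\Z\delta_1'.
\end{equation*}
We write $\bar m$ for the image of $m$ in this lattice, and call it the
\emph{class} of $m$. Then $m$ and $\sigma(m)$ have the same class. It
follows that $\bar\delta_2=\bar\delta_2'$ and
$\bar\delta_3=\bar\delta_3'$. The forms $V_3$ and $V_3'$ descend to
$\bar M$, where they coincide, since both are $1$ at $\bar p$ and $0$ at
$\bar\delta_2$. Likewise $V_2=V_2'$ on $\bar M$.

The images of $P$ and $P'$ in $\bar M$ are contained in the monoid
\begin{equation*}
  \bar P=\N\bar\delta_2\cup\N\bar\delta_3\cup
  \{\mu\in\bar M\ ;\ V_2(\mu)>0,\ V_3(\mu)>0\}.
\end{equation*}
Neither $\bar\delta_2$ nor $\bar\delta_3$ is a sum of two nonzero elements
of $\bar P$.

\subsection{Proof of Theorem~\ref{T-mut}}
Let $(f_m)$ be a good $P$-basis.

\medskip
\textbf{Step 1}.
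We may assume that $\gamma_{q\delta_1}=\gamma^B_q$ for all $q\ge1$.

\smallskip
Replacing $f_m$ by $\chi(m)f_m$, for a character $\chi:M\to\C^*$, does not
change the valuations, and divides each $\kappa_i$ by $\chi(\delta_i)$. So
if $h_1\ge2$ we may assume $\kappa_1=1$.

Suppose that the desired equality holds below $q$. Comparing associativity
in~\eqref{e-product} and~\eqref{e-model}, we see that
$\gamma_{q\delta_1}-\gamma^B_q$ is a $q\delta_1$-cocycle. The element
$q\delta_1$ is singular only if $q=1$ and $h_1\ge2$, and then the cocycle
has $\kappa=0$. By Lemma~\ref{L-cocycle} it is always trivial, and we
remove it by a substitution~\eqref{e-subst}. Each $f_m$ is affected only
finitely many times, as $m+q\delta_1\notin S$ for large $q$. Altogether we
have made a $P$-change, so the basis is still good and has the same
valuations.

\medskip
\textbf{Step 2}.
There is a $P'$-basis $(f'_{m})_{m\in S'}$ such that for every $m\in S$,
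\begin{equation}\label{e-close}
  f'_{\sigma(m)}-f_m\ \text{ involves only elements $f_{m'}$ with }\
  \bar m'\in\bar m+(\bar P\setminus\{0\}).
\end{equation}

\smallskip
Set $g_{\sigma(m)}=f_m$, and let
\begin{equation*}
  Q=\N\delta_1'\cup\{e\in M'\ ;\ \bar e\in\bar P\setminus\{0\}\}.
\end{equation*}
This is a positive monoid, and $V_2',V_3'\in Q^\vee$. By Step~1, the terms
of class $\bar m+\bar m'$ in a product $g_mg_{m'}$ are given by the
multiplication in $B$. The remaining terms have their classes in
$\bar m+\bar m'+(\bar P\setminus\{0\})$. By the primed version
of~\eqref{e-model}, $(g_m)_{m\in S'}$ is therefore a $Q$-basis.

Let $e\in Q$ be singular for $h'$, of type $i$ say. On the plane
$\ell(p)=1$ we have $\ell(e)=\alpha\ell_i-\alpha'$ with $\alpha'>0$. This
function is nonnegative at $V_2'$ and $V_3'$. At one of these two vertices
at least, $\ell_i$ attains its minimum on $\tau_{h'}$. Hence $\alpha>0$,
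and the function is nonnegative on $\tau_{h'}$. Either it is positive on
the whole triangle, or it vanishes on the side opposite to $V_i'$. In the
latter case $e\in\N\delta_i'$, because $\delta_i'$ is primitive. In both
cases $e\in P'$.

Proposition~\ref{P-normal} now turns $(g_m)$ into a $P'$-basis $(g'_m)$ by
a $Q$-change. Thus
\begin{equation*}
  g'_m=g_m+\sum_{q\ge1}\theta_q(m)g_{m+q\delta_1'}
  +\big(\text{terms with class in }\bar m+(\bar P\setminus\{0\})\big).
\end{equation*}
The $\theta_q$ define a unitriangular transformation, whose inverse is a
$P'$-change. Applying this inverse to $(g'_m)$ gives the basis $(f'_m)$.

\medskip
By~\eqref{e-close}, $(f'_m)$ comes from $(g_m)$ by a $Q$-change. Since
$V_j'(\sigma(m))=V_j(m)$ for $j=2,3$, its valuations at $V_2'$ and $V_3'$
are those of $(f_m)$ at $V_2$ and $V_3$. It also follows
from~\eqref{e-close} that its structure constants along $\N\delta_1'$ are
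those of $B$. In particular $\kappa_1'=1$ if $h_1'\ge2$. The next step
therefore completes the proof.

\medskip
\textbf{Step 3}.
If $h_2\ge2$, then $\kappa_2'=\kappa_2$. If $h_3\ge2$, then
$\kappa_3'=\kappa_3$.

\smallskip
By symmetry it is enough to prove the first assertion. Choose a
$2$-relation $(r,s,t)$ in $S$ whose second coordinates are large. Then
$X_r$, $X_s$, $X_t$ do not involve $y_3$. Hence $X_rX_s=X_t^{h_2}$, and
$(\sigma(s),\sigma(r),\sigma(t))$ is a $2$-relation in $S'$. Let
$\lambda:B\to\C$ be the evaluation at the point
$(x,w,y_2,y_3)=(0,0,1,0)$. It vanishes on $X_r$, $X_s$ and $X_t$, each of
which is divisible by $x$ or $w$.

For $F=\sum a_mf_m$ and $\mu\in\bar M$, write
$[F]_\mu=\sum_{\bar m=\mu}a_mX_m\in B$. By Step~1, if the classes
occurring in $F$ and $F'$ lie in $\mu+\bar P$ and $\mu'+\bar P$, then
those in $FF'$ lie in $\mu+\mu'+\bar P$, and
$[FF']_{\mu+\mu'}=[F]_\mu[F']_{\mu'}$. Set
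\begin{equation*}
  D=f_rf_s-f_t^{h_2},\qquad
  D'=f'_{\sigma(r)}f'_{\sigma(s)}-(f'_{\sigma(t)})^{h_2},\qquad
  \mu=h_2\bar t+\bar\delta_2.
\end{equation*}
Since $X_rX_s=X_t^{h_2}$, the classes occurring in $D$ and $D'$, in either
basis, lie in $h_2\bar t+(\bar P\setminus\{0\})$. As $\bar\delta_2$ is
indecomposable in $\bar P$, it follows from~\eqref{e-close} that the
coefficients of class $\mu$ in $D'$ are the same in both bases. The only
basis monomial of class $\mu$ on which $\lambda$ does not vanish is a
power of $y_2$. Its index is $h_2t+\delta_2$ in $S$, and
$h_2\sigma(t)+\delta_2'$ in $S'$. So~\eqref{e-kappa} gives
\begin{equation*}
  \kappa_2=\lambda([D]_\mu)\qquad\text{and}\qquad
  \kappa_2'=\lambda([D']_\mu).
\end{equation*}

For $m\in\{r,s,t\}$, put $Y_m=[f'_{\sigma(m)}-f_m]_{\bar m+\bar\delta_2}$.
Using~\eqref{e-close} and the indecomposability of $\bar\delta_2$ once
more, we find
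\begin{equation*}
  [D']_\mu-[D]_\mu=Y_rX_s+Y_sX_r-h_2Y_tX_t^{h_2-1}.
\end{equation*}
Since $h_2\ge2$, the right hand side is killed by $\lambda$. Hence
$\kappa_2'=\kappa_2$.\qed

\section{The limit valuation}\label{sec-limit}
Define $a_0=a_1=a_2=1$ and $a_{j+3}=4a_{j+1}a_{j+2}-a_j$. By induction,
$a_{j+1}\ge3a_j$ for $j\ge2$. Mutating $(1,1,1)$ successively at
$1,2,3,1,2,\dots$ we get admissible triples $h^{(j)}$ with entries
$a_j,a_{j+1},a_{j+2}$. Starting from the monomial basis,
Theorem~\ref{T-mut} provides a good basis of $\C[[z_1,z_2,z_3]]$ for each
of them.

Now fix any $n\ge3$. We multiply the elements of these bases by all
monomials in $z_4,\dots,z_n$. For $h=h^{(j)}$ this gives a
$(P_h\times\N^{n-3})$-basis of $R$, for the lattice $M_h\times\Z^{n-3}$.
We identify $\ell\in\tau_h$ with the weight
\begin{equation}\label{e-extend}
  \frac1{n-2}(\ell_1,\ell_2,\ell_3,1,\dots,1)\in\R^n.
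\end{equation}
From here on $p$ again denotes $(1,\dots,1)\in\Z^n$, so that $\ell(p)=1$.
By Proposition~\ref{P-disc}~(i) we have $A(\nu_\ell)\le1$ for all
$\ell\in\tau_h$.

Let $\nu_j$ be the valuation at the vertex corresponding to the entry
$a_j$. By Theorem~\ref{T-mut}, it is the same for all the triples among
$h^{(j-2)}$, $h^{(j-1)}$, $h^{(j)}$ that are defined.
Formula~\eqref{e-vertex}, applied to $h^{(j)}$, shows that
\begin{equation*}
  (1+a_j^{-2})^{-1}\nu_j\le\nu_{j+1}\le(1+a_j^{-2})\nu_j.
\end{equation*}
Hence the $\nu_j$ converge pointwise to a centered valuation $\nu_\star$,
and
\begin{equation}\label{e-approx}
  \exp(-2a_j^{-2})\,\nu_j\le\nu_\star\le\exp(2a_j^{-2})\,\nu_j
  \qquad\text{for }j\ge2.
\end{equation}

\subsection{Properties}
Everything we need about $\nu_\star$ is contained in the next two results.
The first says that $\nu_\star$ is maximal among the valuations of log
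discrepancy at most one.

\begin{Prop}\label{P-max}
  We have $A(\nu_\star)=1$. If $\nu\ge\nu_\star$ and $A(\nu)\le1$, then
  $\nu=\nu_\star$.
\end{Prop}

The second says that this maximality has no linear quantitative form.

\begin{Prop}\label{P-unstable}
  There is no constant $C$ with the following property: whenever
  $0<\eta<1$, $\nu\ge(1-\eta)\nu_\star$ and $A(\nu)\le1$, one has
  $|\nu(\fm)-\nu_\star(\fm)|\le C\eta$.
\end{Prop}

\subsection{Proofs}
In both proofs we take $j$ large and use the basis attached to
$h=h^{(j-2)}$. We write $a=a_{j-2}$ and $c=a_j$ for the smallest and the
largest entry of $h$, and $V$ for the vertex giving $\nu_j$. We set
$\eta=3c^{-2}$. By~\eqref{e-markov}, $H\le4c^2$.

\begin{proof}[Proof of Proposition~\ref{P-max}]
  Suppose $\nu\ge\nu_\star$ and $A(\nu)\le1$. Choose a generic weight
  $\ell$ in the interior of $(P_h\times\N^{n-3})^\vee$, with $\ell(p)=1$,
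  such that $\exp(-c^{-2})V\le\ell\le\exp(c^{-2})V$ coordinatewise.
  By~\eqref{e-approx} and~\eqref{e-vertex},
  \begin{equation}\label{e-ell}
    (1-\eta)\nu_\ell\le\nu_\star,\qquad
    \nu_\ell\le e^\eta\nu_\star,\qquad
    \min_i\ell_i\ge\frac{a^2}{12\,n\,c^2}.
  \end{equation}

  Let $f\in\fm$ be a nonzero polynomial. Write $\nu_\ell(f)=\ell(m)$ with
  $m\in S$, and let $k\ge1$ be the largest coordinate of $m$. Then
  $kp-m\in S$. Truncating $f_{kp-m}$, we find a polynomial $g$ with
  $\nu_\ell(g)=k-\nu_\ell(f)$. Proposition~\ref{P-disc}~(ii) applies to
  $fg$ and gives $\nu(fg)\le k$. Therefore
  \begin{equation*}
    \nu(f)\le k-\nu(g)\le k-(1-\eta)(k-\nu_\ell(f))
    \le\nu_\ell(f)+\eta k.
  \end{equation*}
  Since $k\le\nu_\ell(f)/\min_i\ell_i$, we deduce from~\eqref{e-ell} that
  \begin{equation*}
    \nu(f)\le\Big(1+\frac{36\,n}{a^2}\Big)e^\eta\,\nu_\star(f).
  \end{equation*}
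  As $j\to\infty$ we have $a\to\infty$ and $\eta\to0$. Thus
  $\nu(f)\le\nu_\star(f)$, and so $\nu=\nu_\star$.

  By lower semicontinuity, $A(\nu_\star)\le1$. What we just proved applies
  to $\nu=\nu_\star/A(\nu_\star)$, and gives $A(\nu_\star)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-unstable}]
  Suppose that $C$ exists. Every $\ell\in\tau_h$ satisfies
  $\ell\ge(1+c^{-2})^{-1}V$. By~\eqref{e-approx}, this gives
  $\nu_\ell\ge(1-\eta)\nu_\star$. As $A(\nu_\ell)\le1$, we obtain
  \begin{equation*}
    |\nu_\ell(\fm)-\nu_\star(\fm)|\le C\eta
    \qquad\text{for all }\ell\in\tau_h.
  \end{equation*}

  Let $\ell$ be the barycenter of $\tau_h$, and pick
  $m\in S\setminus\{0\}$ with $\ell(m)=\nu_\ell(\fm)$. The three numbers
  $V_i(m)$ are at least $\nu_\star(\fm)-C\eta$, and their mean is at most
  $\nu_\star(\fm)+C\eta$. So they differ from each other by at most
  $6C\eta$. By~\eqref{e-vertex} and~\eqref{e-extend}, for $1\le i,k\le3$
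  we get
  \begin{equation*}
    |m_i-m_k|=(n-2)H\,|V_i(m)-V_k(m)|\le72\,nC.
  \end{equation*}
  But $m_i-m_k$ is divisible by an entry of $h$, and all entries are at
  least $a$. For large $j$ this forces $m_1=m_2=m_3$. Then $\ell(m)$ is a
  positive integer multiple of $1/(n-2)$. This contradicts~\eqref{e-max},
  by which $\nu_\ell(\fm)\le1/n$.
\end{proof}

\begin{Remark}
  Let $n=3$. The lattice $M_h$ has index $h_1h_2h_3$, so a count of
  lattice points shows that $\nu_\ell$ has volume
  $(h_1h_2h_3\ell_1\ell_2\ell_3)^{-1}$. Thus $\nu_j$ has volume
  $64a_j^2/(a_j^2+1)$, and $\nu_\star$ has volume exactly $64$. The volume
  gives no hint of the infinite generation proved below.
\end{Remark}

\section{Singularity exponents}\label{sec-exp}
We keep $n\ge3$, and consider the graded system of $\fm$-primary ideals
\begin{equation*}
  I_k=\{f\in\cO_0\ ;\ \nu_\star(f)\ge k\}.
\end{equation*}

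\begin{Thm}\label{T-alg}
  We have $c(I_\bullet)=1$, and the valuations computing $c(I_\bullet)$
  are exactly the positive multiples of $\nu_\star$. The valuation
  $\nu_\star$ is quasimonomial, but $\gr_{\nu_\star}$ is not a finitely
  generated $\C$-algebra.
\end{Thm}

\begin{Thm}\label{T-psh}
  There is a psh function $u$ on the unit ball in $\C^n$ with the
  following properties:
  \begin{itemize}
  \item[(i)] $e^u$ is continuous, and $u\ge N\log\|z\|+O(1)$ for some $N$;
  \item[(ii)] $c(u)=1$;
  \item[(iii)] if $\Phi$ has logarithmic singularities and
    $u\le\Phi+O(1)$ near the origin, then $c(\Phi)>1$.
  \end{itemize}
\end{Thm}

\begin{Remark}
  By Berndtsson's openness theorem~\cite{Ber}, (ii) implies that $e^{-2u}$
  is not integrable at the origin. By~(iii), $e^{-2\Phi}$ is integrable
  for every majorant $\Phi$ with logarithmic singularities. Hence the
  argument of~\cite{FJ} for the openness conjecture, in the
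  form~\eqref{e-star}, stops exactly at dimension two.
\end{Remark}

The first sentence of Theorem~\ref{T-alg} is a restatement of
Proposition~\ref{P-max}. Indeed, suppose $t=\nu(I_\bullet)>0$. Then
$t^{-1}\nu\ge\nu_\star$ by~\eqref{e-valideal}. Hence
\begin{equation}\label{e-unique}
  \nu(I_\bullet)\le A(\nu),\qquad
  \text{with equality iff $\nu$ is a multiple of $\nu_\star$}.
\end{equation}
This is trivially true when $t=0$ as well. The two negative assertions
both come from the next lemma.

\begin{Lemma}\label{L-key}
  Let $\Phi$ have logarithmic singularities, and suppose that
  $\nu(\Phi)\le\nu(I_\bullet)$ for all quasimonomial valuations $\nu$.
  Then $c(\Phi)>1$.
\end{Lemma}
\begin{proof}
  We use the notation of Section~\ref{sec-log}. On $\Delta_\pi$, consider
  the functions
  \begin{equation*}
    \theta(\mu)=A(\mu)-\mu(\Phi)\qquad\text{and}\qquad
    \rho(\mu)=\mu(\fm)-\nu_\star(\fm)A(\mu).
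  \end{equation*}
  By~\eqref{e-unique}, $\theta$ is nonnegative and can vanish only at
  multiples of $\nu_\star$. Suppose $c(\Phi)\le1$. Then $\theta$ does
  vanish at a nontrivial valuation in $\Delta_\pi$, so
  $\nu_\star(\Phi)=A(\nu_\star)=1$.

  Subdivide $\Delta_\pi$ into finitely many polyhedral cones on which
  $\theta$ and $\rho$ are linear. On each extremal ray, either $\theta>0$,
  or the ray is spanned by $\nu_\star$ and $\rho=0$. Hence
  $|\rho|\le C\theta$ on $\Delta_\pi$ for some constant $C$.

  Now let $\nu\ge(1-\eta)\nu_\star$ with $A(\nu)\le1$, and set
  $\mu=r_\pi\nu$. Then
  \begin{equation*}
    1-\eta\le\nu(\Phi)=\mu(\Phi)\le A(\mu)\le1.
  \end{equation*}
  So $\theta(\mu)\le\eta$ and $|A(\mu)-1|\le\eta$. Since
  $\mu(\fm)=\nu(\fm)$, we conclude that
  \begin{equation*}
    |\nu(\fm)-\nu_\star(\fm)|\le(C+\nu_\star(\fm))\,\eta.
  \end{equation*}
  This contradicts Proposition~\ref{P-unstable}.
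\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-alg}]
  We have proved the first sentence. Together with Xu's theorem, recalled
  in Section~\ref{sec-graded}, it shows that $\nu_\star$ is quasimonomial.

  Suppose that $\gr_{\nu_\star}$ is generated by the classes of
  $\phi_1,\dots,\phi_r\in\fm$. Then every $f\in\fm$ is a linear
  combination of monomials in the $\phi_i$ of value at least
  $\nu_\star(f)$, up to a remainder of arbitrarily large value.
  By~\eqref{e-approx}, the remainder lies in an arbitrarily high power of
  $\fm$. In particular, the $\phi_i$ generate $\fm$. Set
  \begin{equation*}
    \Phi=\max_i\nu_\star(\phi_i)^{-1}\log|\phi_i|.
  \end{equation*}
  If $\nu(\Phi)=t>0$, then $\nu$ is centered, and the expansion above
  gives $\nu\ge t\nu_\star$. So $\nu(\Phi)\le\nu(I_\bullet)$ for all
  $\nu$, and Lemma~\ref{L-key} yields $c(\Phi)>1$. But~\eqref{e-cPhi}
  gives $c(\Phi)\le A(\nu_\star)/\nu_\star(\Phi)=1$, a contradiction.
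\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-psh}]
  We use a standard way of attaching a psh function to a graded system. It
  goes back to Siu; see~\cite{KS}. Choose finitely many polynomials
  $\psi_{ki}$ generating $I_k$, among them a power of each coordinate. Set
  \begin{equation*}
    u_k=\frac1k\max_i\log|\psi_{ki}|-C_k,
  \end{equation*}
  where $C_k$ is so large that $u_k\le-k$ on the unit ball. Let
  $u=\sup_ku_k$. This function is the decreasing limit of
  $\max\{u_1,\dots,u_k,-k\}$, so it is psh. The exponentials converge
  uniformly and $u\ge u_1$, which proves~(i).

  From $u\ge u_k$ we get $c(u)\ge k\,c(I_k)$ for all $k$. Hence
  $c(u)\ge c(I_\bullet)=1$. For the converse, let $\nu=\ord_E$ be a
  centered divisorial valuation, where $E$ lies on a modification $\pi$.
  Choose coordinates at a general point of $E$ in which $E=\{y_1=0\}$. The
  functions $u_k\circ\pi-\nu(I_\bullet)\log|y_1|$ are psh. By the maximum
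  principle in the variable $y_1$, they have a common upper bound on a
  small polydisc. Thus $u\circ\pi\le\nu(I_\bullet)\log|y_1|+O(1)$ there.
  The Jacobian of $\pi$ vanishes to order $A(\nu)-1$ along $E$, so
  $c(u)\le A(\nu)/\nu(I_\bullet)$. A valuation that is not centered has
  $\nu(I_\bullet)=0$. Hence~\eqref{e-cI} gives $c(u)\le1$, and~(ii)
  follows.

  Finally, let $\Phi$ be as in~(iii). Then $u_k\le\Phi+O(1)$ for each $k$.
  Comparing orders of vanishing at a general point of a divisor, we get
  $\nu(\Phi)\le\nu(I_k)/k$ for every divisorial $\nu$. By continuity on
  cones, this extends to all quasimonomial $\nu$. Taking the infimum over
  $k$, we see that Lemma~\ref{L-key} applies, and $c(\Phi)>1$.
\end{proof}

\appendix
\section{Log discrepancies of toric degenerations}
Here we prove the two parts of Proposition~\ref{P-disc}. Both are of a
familiar kind. The first is a Jacobian computation, and the second rests
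on inversion of adjunction.

\begin{proof}[Proof of Proposition~\ref{P-disc}~(i)]
  The valuation $\nu_\ell$ depends continuously on $\ell$, and $A$ is
  lower semicontinuous. So we may assume that $\ell$ is generic. Then
  $\nu=\nu_\ell$ has rational rank $n$.

  Take linearly independent vectors $m^1,\dots,m^n\in S$, and polynomials
  $g_i$ with $\nu(g_i)=\ell(m^i)$. On a suitable smooth model, $\nu$ is
  monomial in coordinates $y_1,\dots,y_n$ at a closed point, and each
  $g_i$ is a unit times a monomial in the $y_j$. The matrix of exponents
  is invertible, since the $\nu(g_i)$ are independent over $\Q$. Hence
  $\bigwedge dg_i/g_i$ is a unit times $\bigwedge dy_j/y_j$. Now $A(\nu)$
  is the value of the ratio of $\bigwedge dz_j$ to the latter form. If $J$
  denotes the Jacobian determinant of the $g_i$, this gives
  \begin{equation*}
    A(\nu)=\sum_i\nu(g_i)-\nu(J).
  \end{equation*}
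  Since $\nu(J)\in\ell(S)$, we have $A(\nu)=\ell(q)$ for some
  $q\in\sum_im^i-S$. As $\ell$ is injective on $M$, the vector $q$ does
  not depend on the $m^i$.

  Fix $k$. Take $m^k=p$, and for $i\ne k$ take $m^i$ on the $i$th axis. We
  obtain $q_k\le1$. This holds for every $k$, so $A(\nu)\le\ell(p)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-disc}~(ii)]
  We must show that $c(g)\ge1/k$. As $\ell$ is generic, $kp$ is the only
  index of least weight in the expansion of $g$. This remains true for
  nearby weights. We may therefore replace $\ell$ by an integral weight in
  the interior of $Q^\vee$ with the same property.

  Let $J_d$ be the ideal $\{\nu_\ell\ge d\}$ in $\C[z_1,\dots,z_n]$.
  Choose polynomials $\phi_i\in\fm$, including the coordinates, whose
  classes generate $\gr_{\nu_\ell}=\C[S]$. Let $J_d'$ be the ideal
  generated by the monomials in the $\phi_i$ of value at least $d$. Then
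  $J_d=J_d'+J_{d'}$ for all $d'\ge d$. The ideal $J_d'$ contains a power
  of $\fm$, hence contains $J_{d'}$ for large $d'$. So $J_d=J_d'$, and the
  algebra $\bigoplus_{d\in\Z}J_dt^{-d}$ is generated by $t$ and the
  elements $\phi_it^{-\nu_\ell(\phi_i)}$.

  Its spectrum $\cX$ is flat over the $t$-line, and equals
  $\C^n\times\C^*$ over $t\ne0$. The central fiber is $X_0=\Spec\C[S]$.
  This is the quotient of $\C^n$ by a finite diagonal group, which lies in
  $\mathrm{SL}_n$ because $p\in M$. So $X_0$ is normal and Gorenstein, and
  the same holds for $\cX$.

  Let $D$ be the divisor of $gt^{-\nu_\ell(g)}$ on $\cX$. Its restriction
  to $X_0$ is the divisor of the monomial with exponent $kp$, that is, $k$
  times the reduced toric boundary. Hence $(X_0,sD|_{X_0})$ is klt for
  every rational $s$ with $0<s<1/k$. By inversion of
  adjunction~\cite[Theorem~5.50]{KM}, the pair $(\cX,X_0+sD)$ is then plt
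  in a neighborhood of $X_0$. The closure of $\{0\}\times\C^*$ meets
  $X_0$, since all the generators other than $t$ vanish on it. It follows
  that $(\C^n,s\operatorname{div}g)$ is klt at the origin. Thus
  $c(g)\ge1/k$.
\end{proof}

\begin{thebibliography}{LXZ}

\bibitem[AZ]{AZ}
H.~Abban and Z.~Zhuang.
\emph{K-stability of Fano varieties via admissible flags}.
Forum Math. Pi \textbf{10} (2022), e15.

\bibitem[Alt]{Alt}
K.~Altmann.
\emph{Computation of the vector space $T^1$ for affine toric varieties}.
J. Pure Appl. Algebra \textbf{95} (1994), 239--259.

\bibitem[Ber]{Ber}
B.~Berndtsson.
\emph{The openness conjecture and complex Brunn--Minkowski inequalities}.
In: Complex geometry and dynamics, Abel Symp. \textbf{10}, Springer, 2015,
29--44.

\bibitem[Blu]{Blu}
H.~Blum.
\emph{On divisors computing MLD's and LCT's}.
Bull. Korean Math. Soc. \textbf{58} (2021), 113--132.

\bibitem[BFJ]{BFJ}
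S.~Boucksom, C.~Favre and M.~Jonsson.
\emph{Valuations and plurisubharmonic singularities}.
Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 449--494.

\bibitem[Bou]{Bou}
P.~Bousseau.
\emph{Scattering diagrams, stability conditions, and curve counting on
$\mathbf{P}^2$}.
J. Algebraic Geom. \textbf{31} (2022), 593--686.

\bibitem[DK]{DK}
J.-P.~Demailly and J.~Koll\'ar.
\emph{Semi-continuity of complex singularity exponents and
K\"ahler--Einstein metrics on Fano orbifolds}.
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 525--556.

\bibitem[FJ]{FJ}
C.~Favre and M.~Jonsson.
\emph{Valuations and multiplier ideals}.
J. Amer. Math. Soc. \textbf{18} (2005), 655--684.

\bibitem[GZ]{GZ}
Q.~Guan and X.~Zhou.
\emph{A proof of Demailly's strong openness conjecture}.
Ann. of Math. (2) \textbf{182} (2015), 605--616.

\bibitem[Hac]{Hac}
P.~Hacking.
\emph{Exceptional bundles associated to degenerations of surfaces}.
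Duke Math. J. \textbf{162} (2013), 1171--1202.

\bibitem[HP]{HP}
P.~Hacking and Y.~Prokhorov.
\emph{Smoothable del Pezzo surfaces with quotient singularities}.
Compos. Math. \textbf{146} (2010), 169--192.

\bibitem[Ilt]{Ilt}
N.~Ilten.
\emph{Mutations of Laurent polynomials and flat families with toric
fibers}.
SIGMA \textbf{8} (2012), 047.

\bibitem[JM]{JM}
M.~Jonsson and M.~Musta\c{t}\u{a}.
\emph{Valuations and asymptotic invariants for sequences of ideals}.
Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

\bibitem[KS]{KS}
D.~Kim and H.~Seo.
\emph{Jumping numbers of analytic multiplier ideals} (with an appendix by
S.~Boucksom).
Ann. Polon. Math. \textbf{124} (2020), 257--280.

\bibitem[KM]{KM}
J.~Koll\'ar and S.~Mori.
\emph{Birational geometry of algebraic varieties}.
Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.

\bibitem[LX]{LX}
Y.~Liu and C.~Xu.
\emph{A note on Koll\'ar valuations}.
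Preprint, 2024.

\bibitem[LXZ]{LXZ}
Y.~Liu, C.~Xu and Z.~Zhuang.
\emph{Finite generation for valuations computing stability thresholds and
applications to K-stability}.
Ann. of Math. (2) \textbf{196} (2022), 507--566.

\bibitem[Pri]{Pri}
T.~Prince.
\emph{The tropical superpotential for $\mathbf{P}^2$}.
Algebr. Geom. \textbf{7} (2020), 30--58.

\bibitem[Xu]{Xu}
C.~Xu.
\emph{A minimizing valuation is quasi-monomial}.
Ann. of Math. (2) \textbf{191} (2020), 1003--1030.

\bibitem[XZ1]{XZ1}
C.~Xu and Z.~Zhuang.
\emph{Stable degenerations of singularities}.
J. Amer. Math. Soc. \textbf{38} (2025), 585--626.

\bibitem[XZ2]{XZ2}
C.~Xu and Z.~Zhuang.
\emph{Open problems in K-stability of Fano varieties}.
arXiv:2601.15576.

\end{thebibliography}

\end{document}
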